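\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\scrA{{\mathcal A}}
\def\scrB{{\mathcal B}}
\def\scrC{{\mathcal C}}
\def\scrD{{\mathcal D}}
\def\scrF{{\mathcal F}}
\def\scrG{{\mathcal G}}
\def\scrP{{\mathcal P}}
\def\scrQ{{\mathcal Q}}
\def\scrR{{\mathcal R}}
\def\scrU{{\mathcal U}}
\def\scrV{{\mathcal V}}
\def\e{\mathrm{e}}
\def\diag{\operatorname{diag}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}

\numberwithin{equation}{section}

\begin{document}

\title[Steinhaus and Littlewood problems with one prime]{Steinhaus and Littlewood problems with one prime, for all pairs of real numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 2020: 11J13, 11J71, 37A44}

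\begin{abstract}
The Littlewood conjecture asserts that $\inf_q q\|q\alpha\|\|q\beta\|=0$ for all real $\alpha,\beta$. We prove it for all pairs once $\beta$ may be multiplied by powers of a single prime: for every $\alpha$, every prime $p$ with at most one exception, and every $\beta$, we have $\inf_{q,n}q\|q\alpha\|\|p^nq\beta\|=0$. The same holds for the dual conjecture on linear forms, with a $p$-adic weight on one coefficient. We also show that the number of gaps in the corresponding two-dimensional Steinhaus problem, for triangles or ellipses, is unbounded for every pair of irrationals. The main step is an analogue of Furstenberg's $\times2\times3$ theorem, in which the powers of one generator are replaced by the continued fraction denominators of an arbitrary badly approximable number.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Steinhaus problem}

Throughout, $\scrD\subset\RR^2$ is a bounded convex set with non-empty interior, $\TT=\RR/\ZZ$, and $\|\cdot\|$ is the distance to the nearest integer. The points
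\[
i\alpha+j\beta \bmod 1,\qquad (i,j)\in\ZZ^2\cap\scrD,
\]
cut $\TT$ into arcs, and we write $G((\alpha,\beta),\scrD)$ for the number of different lengths among them. For $T=\diag(T_1,T_2)$ put $\scrD_T=\{xT\mid x\in\scrD\}$.

With one variable in place of two, there are never more than three lengths. Erd\H{o}s asked whether, in two variables, the number is unbounded for \emph{every} rationally independent pair \cite{GS}. For homothetic dilations the answer is no, by work of Boshernitzan and Dyson; see \cite{BHJRS} and also \cite{BK}. Haynes and Marklof \cite{HM} proved that it is yes for almost every pair. They also showed that
\begin{equation}\label{HMcond}
\sup_{T_1,T_2\geq1}G((\alpha,\beta),\scrD_T)=\infty
\end{equation}
implies the Littlewood conjecture for $(\alpha,\beta)$, provided $\scrD$ contains a square $[0,\epsilon)^2$. A proof of \eqref{HMcond} for all independent pairs would thus settle that conjecture.

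We will obtain statements about all pairs, for both problems, by allowing $\beta$ to be multiplied by the powers of one integer $b\geq2$. A few bases have to be set aside. If $\alpha$ is badly approximable, with continued fraction denominators $q_k$, let $E(\alpha)$ be the set of integers $b\geq 2$ for which the limit points of the sequence $\log_b q_k \bmod 1$ form a set of upper box dimension zero. For every other real $\alpha$ put $E(\alpha)=\emptyset$. By Proposition \ref{prop:cobham} below, any two elements of $E(\alpha)$ are multiplicatively dependent. In particular,
\begin{equation}\label{oneprime}
\text{$E(\alpha)$ contains at most one prime.}
\end{equation}
Note that $E(\alpha)$ does not depend on $\beta$. By an \emph{edge} of $\scrD$ we mean a maximal line segment of positive length in its boundary.

\begin{thm}\label{thm:gaps}
Let $\alpha,\beta$ be irrational and let $b\geq2$, $b\notin E(\alpha)$. Assume that $\scrD$ has no two parallel edges, or that $\alpha$ is badly approximable. Then
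\begin{equation}\label{gapsconcl}
\sup_{n\geq0}\ \sup_{T_1,T_2\geq1}G((\alpha,b^n\beta),\scrD_T)=\infty .
\end{equation}
\end{thm}

This applies to every pair of irrationals when $\scrD$ is a disc, or a triangle as in the harmonic oscillator problem of \cite{BHJRS}.

\subsection{The Littlewood conjecture}

The conjecture is the assertion that
\begin{equation}\label{LC}
\liminf_{q\to\infty}q\,\|q\alpha\|\,\|q\beta\|=0
\end{equation}
for all $\alpha,\beta\in\RR$. Its $p$-adic analogue, due to de Mathan and Teuli\'e \cite{dMT}, is that
\begin{equation}\label{pLC}
\inf_{q\geq1}q\,|q|_p\,\|q\beta\|=0
\end{equation}
for all $\beta\in\RR$ and all primes $p$. Both are open. They hold outside sets of Hausdorff dimension zero, by the theorems of Einsiedler, Katok and Lindenstrauss \cite{EKL} and of Einsiedler and Kleinbock \cite{EK}. For a given prime, the results known to us that have no exceptional set require a second non-archimedean weight. Furstenberg's theorem \cite{Fur} gives \eqref{pLC} for all $\beta$ once a second prime is inserted \cite{EK}. This was made effective in \cite{BLMV}, and Harrap and Haynes \cite{HH} replaced the second prime by a more general pseudo-absolute value. Our main theorem shows that a second \emph{real} number has the same effect.

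\begin{thm}\label{thm:main}
Let $\alpha\in\RR$ and $b\geq 2$, $b\notin E(\alpha)$. Then for every irrational $\beta$ and every $\delta\in\RR$,
\begin{equation}\label{mainconcl}
\liminf_{q\to\infty}\ \inf_{n\geq0}\ q\,\|q\alpha\|\,\|b^nq\beta-\delta\|=0 .
\end{equation}
\end{thm}

For $\delta=0$ the conclusion is trivially true for rational $\beta$ as well. Hence by \eqref{oneprime} we have, for example,
\[
\inf_{q\geq1,\,n\geq0}\ q\,\|q\alpha\|\,\min\big(\|2^nq\beta\|,\|3^nq\beta\|\big)=0
\qquad\text{for all }\alpha,\beta\in\RR .
\]
Products $2^m3^n$ are not used here.

The next theorem is the version for linear forms. Without the factor $|y|_p$ it would be equivalent to \eqref{LC}, by \cite{CSD}. Restricted to $x=0$ it would be \eqref{pLC}.

\begin{thm}\label{thm:dual}
Let $\alpha\in\RR$. For every prime $p$, with at most one exception depending only on $\alpha$, and for every $\beta\in\RR$,
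\begin{equation}\label{dualconcl}
\inf_{(x,y)\in\ZZ^2\setminus\{0\}}\max(1,|x|)\,\max(1,|y|\,|y|_p)\,\|x\alpha+y\beta\|=0 .
\end{equation}
\end{thm}

If $\alpha$ may be multiplied too, no base needs to be excluded.

\begin{thm}\label{thm:two}
Let $a,b\geq2$ be multiplicatively independent integers. For all irrational $\alpha,\beta$ and all $\delta\in\RR$,
\begin{equation}
\inf_{q\geq1,\ m,n\geq0}\ q\,\|a^mq\alpha\|\,\|b^nq\beta-\delta\|=0 .
\end{equation}
If $\scrD$ has no two parallel edges, then $G((a^m\alpha,b^n\beta),\scrD_T)$ is unbounded as $m,n\geq0$ and $T_1,T_2\geq1$ vary.
\end{thm}

These results do not settle \eqref{LC} or \eqref{pLC}, and we are unable to remove the one possible exceptional prime from Theorem \ref{thm:dual}.

\subsection{Dense orbits and the Slater problem}

Let $\Gamma=\SL(3,\ZZ)$, and identify $X_3=\Gamma\backslash\SL(3,\RR)$ with the space of unimodular lattices through $\Gamma M\mapsto\ZZ^3M$. As in \cite{HM}, put
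\begin{equation}\label{AT}
A_T(\alpha,\beta)=\begin{pmatrix}1&0&\alpha\\0&1&\beta\\0&0&1\end{pmatrix}
\diag(T_1^{-1},T_2^{-1},T_1T_2).
\end{equation}
The essential case of Theorems \ref{thm:gaps}--\ref{thm:dual} is that of badly approximable $\alpha$, and there we prove considerably more.

\begin{thm}\label{thm:dense}
Let $\alpha$ be badly approximable, with denominators $q_k$, and let $b\geq2$, $b\notin E(\alpha)$. Then for every irrational $\beta$ and every $R\geq1$:
\begin{enumerate}
\item[(i)] the numbers $b^nq_k\beta$, with $n\geq0$ and $k\geq R$, are dense in $\TT$;
\item[(ii)] the points $\Gamma A_T(\alpha,b^n\beta)$, with $n\geq0$ and $T_1,T_2\geq R$, are dense in $X_3$.
\end{enumerate}
\end{thm}

For quadratic $\alpha$, part (i) follows from Berend's theorem \cite{Ber}. In general the $q_k$ do not come from any semigroup action, and their distribution in residue classes is not under our control. Compare \cite{Katz}, where density is proved for products of $b^n$ with two sequences that admit $p$-adic interpolation.

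Now let $\scrD$ be open. For large $T_1,T_2$ we may view $\scrD_{T^{-1}}$ as a subset of $\TT^2$. The Slater problem concerns the number $L((\alpha,\beta),\scrD_{T^{-1}})$ of distinct first return times to this set under translation by $(\alpha,\beta)$.

\begin{cor}\label{cor:slater}
Under the hypotheses of Theorem \ref{thm:dense}, $L((\alpha,b^n\beta),\scrD_{T^{-1}})$ is unbounded as $n\geq0$ and $T_1,T_2\geq R$ vary.
\end{cor}

\subsection{Outline}

In Section \ref{sec:res} we prove \eqref{oneprime}, together with a variant needed for Theorem \ref{thm:two}. In Section \ref{sec:skew} we regard the pairs $(q_k\beta,q_{k-1}\beta)$ as an orbit of a skew product over the continued fraction shift. This map commutes with multiplication by $b$, and we show that the latter has positive entropy on the relevant limit set when $b\notin E(\alpha)$. The use of difference sets for this purpose goes back to \cite{Fur}, and our step is modelled on \cite{BLMV,HH}.

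Section \ref{sec:rigid} shows that positive entropy forces the limit set to contain a whole torus. The argument adapts the proof of Rudolph's theorem \cite{Rud}, in the form given by Parry \cite{Par}, to a non-constant sequence of matrices. Theorem \ref{thm:dense} is deduced in Section \ref{sec:lattices}, and Theorems \ref{thm:gaps}--\ref{thm:two} in Section \ref{sec:proofs}.

\section{Resonant bases}\label{sec:res}

Call a bounded subset of $\RR^d$ or $\TT^d$ \emph{thin} if its upper box dimension is zero. Finite unions, finite products and Lipschitz images of thin sets are thin.

For irrational $\alpha=[c_0;c_1,c_2,\ldots]$ with convergents $p_k/q_k$, set
\[
r_k=\frac{q_{k-1}}{q_k}=[0;c_k,\ldots,c_1],\qquad x_k=[0;c_{k+1},c_{k+2},\ldots].
\]
We will use the classical identities
\begin{equation}\label{cf}
\alpha=\frac{p_k+p_{k-1}x_k}{q_k+q_{k-1}x_k},\qquad p_kq_{k-1}-p_{k-1}q_k=(-1)^{k-1}.
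\end{equation}
Let $B_M$ be the set of irrationals with $c_k\leq M$ for all $k\geq1$. The badly approximable numbers are the union of these sets. For non-empty $\scrA\subset B_M$, let $K_b(\scrA)\subset\TT$ be the set of all limits of sequences
\[
\log_bq_{k_i}(\alpha_i)\bmod1,\qquad\alpha_i\in\scrA,\quad k_i\to\infty .
\]
We say that $\scrA$ is \emph{$b$-resonant} if $K_b(\scrA)$ is thin. For $\alpha\in B_M$, we thus have $b\in E(\alpha)$ exactly when $\{\alpha\}$ is $b$-resonant.

\begin{prop}\label{prop:cobham}
If $a,b\in E(\alpha)$, then $\log a/\log b$ is rational.
\end{prop}

\begin{proof}
We have $\alpha\in B_M$ for some $M$. Put $C=\log(M+1)$ and $\gamma(t)=(t/\log a,\,t/\log b)\in\TT^2$. Since $q_{k+1}\leq(M+1)q_k$, each $t\geq0$ can be written as $\log q_k+u$ with $0\leq u\leq C$. Therefore every limit point of $\gamma(t)$, as $t\to\infty$, lies in
\[
\big(K_a(\{\alpha\})\times K_b(\{\alpha\})\big)+\gamma([0,C]).
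\]
This set has upper box dimension at most one. If $\log a/\log b$ were irrational, every point of $\TT^2$ would be such a limit point, by Kronecker's theorem.
\end{proof}

Let $\Sigma=\{1,\ldots,M\}^\ZZ$, with the shift $(\sigma\omega)_i=\omega_{i+1}$, and put
\[
r(\omega)=[0;\omega_0,\omega_{-1},\ldots],\qquad x(\omega)=[0;\omega_1,\omega_2,\ldots].
\]
For $\alpha\in B_M$ and $k\geq0$ define $\omega^{\alpha,k}\in\Sigma$ by $\omega^{\alpha,k}_i=c_{k+i}$ for $i>-k$, and $\omega_i^{\alpha,k}=1$ otherwise. If $k_i\to\infty$ and $\omega^{\alpha_i,k_i}\to\omega$, then $r_{k_i}(\alpha_i)\to r(\omega)$ and $x_{k_i}(\alpha_i)\to x(\omega)$.

\begin{prop}\label{prop:orbit}
Let $a,b\geq2$ be multiplicatively independent, and suppose that $\scrA=\{a^m\alpha\mid m\geq0\}$ is contained in $B_M$. Then $\scrA$ is not $b$-resonant.
\end{prop}

\begin{proof}
Assume that $K=K_b(\scrA)$ is thin. Let $\Sigma'$ be the set of limits of sequences $\omega^{\alpha_i,k_i}$ with $\alpha_i\in\scrA$ and $k_i\to\infty$. It satisfies $\sigma\Sigma'=\Sigma'$. For $\omega\in\Sigma'$ we have $r(\omega)\in[(M+1)^{-1},1]$ and $\log_br(\omega)\bmod 1\in K-K$. Hence $r(\Sigma')$ is thin.

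Next we show that $x(\Sigma')$ is thin. The continued fraction cylinders of order $\ell$ with digits at most $M$ have disjoint interiors, and their lengths lie between $\frac12(M+1)^{-2\ell}$ and $2^{1-\ell}$. So $r(\Sigma')$ meets $\e^{o(\ell)}$ of them. This means that $\e^{o(\ell)}$ words of length $\ell$ occur in $\Sigma'$. Consequently $x(\Sigma')$ is covered by $\e^{o(\ell)}$ intervals of length $2^{1-\ell}$, as required.

Let $\alpha',\alpha''\in\scrA$ have different fractional parts, and let $k+1\geq1$ be the first index at which the partial quotients of these fractional parts differ. Write $x'=x_k(\alpha')$ and $x''=x_k(\alpha'')$. By \eqref{cf},
\begin{equation}\label{diff}
\big|\{\alpha'\}-\{\alpha''\}\big|=\frac{|x'-x''|}{q_k^2\,(1+r_kx')(1+r_kx'')} .
\end{equation}
The subsets of $B_M\cap(0,1)$ with prescribed first partial quotient are compact and disjoint, so $|x'-x''|\geq\kappa$ for some $\kappa=\kappa(M)>0$. Thus, along any sequence of pairs for which \eqref{diff} tends to zero, we have $k\to\infty$. Every limit point mod $1$ of the base $b$ logarithm of \eqref{diff} then belongs to
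\[
K'=\Big\{-2t+\log_b\frac{|x'-x''|}{(1+rx')(1+rx'')}\Big\}\subset\TT,
\]
where $t\in K$, $r\in r(\Sigma')$, and $x',x''\in x(\Sigma')$ satisfy $|x'-x''|\geq\kappa$. The set $K'$ is a Lipschitz image of a thin set, so it is thin.

Since $\alpha$ is irrational, there are pairs in $\scrA$ whose fractional parts differ by $\eta_i>0$, with $\eta_i\to0$. We may assume that $\log_b\eta_i\to u$ in $\TT$. Fix $j\geq0$ and multiply each pair by $a^j$. The elements of $B_M$ are bounded away from $\ZZ$, so for large $i$ the new fractional parts differ by exactly $a^j\eta_i$. It follows that $u+j\log_ba\in K'$ for every $j\geq0$. These points are dense in $\TT$, a contradiction.
\end{proof}

\section{The Littlewood problem in terms of a skew product}\label{sec:skew}

On $W=\Sigma\times\TT^2$ consider the commuting maps
\begin{equation}
U(\omega,\theta_1,\theta_2)=(\sigma\omega,\ \omega_1\theta_1+\theta_2,\ \theta_1),\qquad
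V(\omega,\theta)=(\omega,b\theta).
\end{equation}
The map $U$ is a homeomorphism. It acts on the fibre over $\omega$ by an element of $\GL(2,\ZZ)$ that depends only on $\omega$. For $\alpha\in B_M$ and $\xi\in\TT$ put
\[
w(\alpha,k,\xi)=\big(\omega^{\alpha,k},\ q_k(\alpha)\xi,\ q_{k-1}(\alpha)\xi\big).
\]
Then $Uw(\alpha,k,\xi)=w(\alpha,k+1,\xi)$ and $Vw(\alpha,k,\xi)=w(\alpha,k,b\xi)$.

Fix a non-empty $\scrA\subset B_M$ and an irrational $\beta$. Let $Y\subset W$ be the set of all limits of sequences
\begin{equation}\label{Ydef}
w(\alpha_i,k_i,b^{n_i}\beta),\qquad\alpha_i\in\scrA,\quad n_i\geq0,\quad k_i\to\infty .
\end{equation}
It is compact, $UY=Y$ and $VY\subset Y$. Let $\Xi$ be the closure of $\{b^n\beta\mid n\geq0\}$ in $\TT$. The set $Y$ is unchanged if in \eqref{Ydef} we allow arbitrary points of $\Xi$ in place of $b^{n_i}\beta$.

\begin{prop}\label{prop:entropy}
If $\scrA$ is not $b$-resonant, then $V|_Y$ has positive topological entropy.
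\end{prop}

\begin{proof}
We first find $s\in[\frac1{2b},\frac12]$ such that
\begin{equation}\label{scales}
sb^{-l}\in\Xi-\Xi\qquad\text{for all }l\geq0 .
\end{equation}
As $\Xi$ is infinite, $\Xi-\Xi$ contains numbers $s_ib^{-l_i}$ with $s_i\in[\frac1{2b},\frac12]$ and $l_i\to\infty$. Being invariant under multiplication by $b$, it contains $s_ib^{-l}$ for $0\leq l\leq l_i$. Since $\Xi-\Xi$ is closed, any limit point $s$ of the $s_i$ satisfies \eqref{scales}.

Let $Z\subset\TT$ be the image of $Y$ under the coordinate $\theta_1$. It is closed and $bZ\subset Z$. Given $t\in K_b(\scrA)$, we can choose $\alpha_i\in\scrA$, $k_i\to\infty$ and $l_i\geq0$ such that $q_{k_i}(\alpha_i)b^{-l_i}\to b^u$, where $u\in[-1,0]$ and $u\equiv t\bmod1$. By \eqref{scales} there are $\xi_i,\xi_i'\in\Xi$ with $\xi_i-\xi_i'=sb^{-l_i}$. Along a subsequence, $w(\alpha_i,k_i,\xi_i)$ and $w(\alpha_i,k_i,\xi_i')$ converge to points of $Y$ whose $\theta_1$-coordinates differ by $sb^u$. Hence $K_b(\scrA)$ lies in the image of $(Z-Z)\cap[s/b,s]$ under the Lipschitz map $z\mapsto\log_b(z/s)\bmod1$.

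Since $K_b(\scrA)$ is not thin, neither is $Z$. For a closed subset of $\TT$ invariant under multiplication by $b$, the topological entropy equals $\log b$ times the box dimension \cite[Prop.~III.1]{Fur}. So this factor of $V|_Y$ has positive entropy.
\end{proof}

\section{Rigidity of invariant sets with positive entropy}\label{sec:rigid}

\begin{prop}\label{prop:rigid}
Let $Y\subset W$ be closed, with $UY=Y$ and $VY\subset Y$. If $V|_Y$ has positive topological entropy, then $Y$ contains $\{\omega\}\times\TT^2$ for some $\omega\in\Sigma$.
\end{prop}

We need two lemmas. The first expresses the hyperbolicity of $U$ on the fibres.

\begin{lem}\label{lem:hyp}
Let $\omega\in\Sigma$ and $m\geq1$, and let $d_{-m-1},\ldots,d_m$ be real numbers with $d_{i+1}=\omega_{i+1}d_i+d_{i-1}$ for $-m\leq i<m$. Then
\[
\max(|d_m|,|d_{-m-1}|)\geq2^{m/2-1}(|d_0|+|d_{-1}|).
\]
\end{lem}

\begin{proof}
If $d_0d_{-1}\geq0$, no two of the terms with $i\geq-1$ have opposite signs, and $|d_{i+1}|\geq|d_i|+|d_{i-1}|$ for $i\geq0$. If $d_0d_{-1}<0$, the terms with $i\leq0$ alternate in sign, and $|d_{i-1}|\geq|d_i|+|d_{i+1}|$ for $i\leq-1$. In either case the maximum is at least $|d_0|+|d_{-1}|$ times the $m$th Fibonacci number, which is at least $2^{m/2-1}$.
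\end{proof}

For the basic properties of entropy we refer to \cite{Wal}. Relations between $\sigma$-algebras are understood modulo null sets. Let $S$ be a measure preserving map, $\scrR$ a finite partition, and $\scrG$ a $\sigma$-algebra with $S^{-1}\scrG=\scrG$. The relative entropy is
\begin{equation}\label{relent}
h(S,\scrR\mid\scrG)=\lim_{m\to\infty}\frac1mH\Big(\bigvee_{i=0}^{m-1}S^{-i}\scrR\,\Big|\,\scrG\Big)
=H\Big(\scrR\,\Big|\,\scrG\vee\bigvee_{i\geq1}S^{-i}\scrR\Big).
\end{equation}

\begin{lem}\label{lem:rel}
In this situation, let $\scrQ_1,\scrQ_2,\ldots$ be successively finer finite partitions with $S^{-1}(\scrG\vee\scrQ_j)=\scrG\vee\scrQ_j$ for all $j$. If $\scrG'=\scrG\vee\bigvee_j\scrQ_j$, then $h(S,\scrR\mid\scrG')=h(S,\scrR\mid\scrG)$.
\end{lem}

\begin{proof}
Conditioning on $\scrQ_j$ changes an entropy by at most $H(\scrQ_j)$. So the first formula in \eqref{relent} gives $h(S,\scrR\mid\scrG\vee\scrQ_j)=h(S,\scrR\mid\scrG)$. Now let $j\to\infty$ in the second formula, using the increasing martingale theorem.
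\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Let $\scrB$ be the Borel $\sigma$-algebra of $W$, and $\scrC$ the $\sigma$-algebra generated by the coordinate $\omega$. Let $\scrP_m$ be the partition of $W$ induced by the standard partition of $\TT^2$ into half-open squares of side $b^{-m}$. Thus $\scrP_m=\bigvee_{0\leq i<m}V^{-i}\scrP_1$.

{\em Step 1.} We construct a measure invariant under both maps. By the variational principle, $Y$ carries a $V$-invariant probability measure $\nu$ of positive entropy. Since $U$ is a homeomorphism commuting with $V$, and entropy is affine, the averages $N^{-1}\sum_{0\leq j<N}U^j_*\nu$ all have the same $V$-entropy as $\nu$.

Because $V$ fixes $\omega$, the entropy of a $V$-invariant measure equals that of its projection to $\TT^2$ under multiplication by $b$. That map is positively expansive, so entropy is upper semicontinuous. A weak limit point $\mu$ of the averages is therefore supported on $Y$, invariant under $U$ and $V$, and satisfies
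\[
h:=h_\mu(V)=h_\mu(V,\scrP_1)>0 .
\]

All entropies below refer to $\mu$. Fix $n\geq1$. Apply Lemma \ref{lem:rel} with $S=V^n$, $\scrR=\scrP_n$, $\scrG$ trivial and $\scrG'=\scrC$. As $\scrC\vee\bigvee_{i\geq1}V^{-ni}\scrP_n=V^{-n}\scrB$, we obtain
\begin{equation}\label{nh}
\lim_{N\to\infty}\frac1NH(\scrP_{nN}\mid\scrC)=H(\scrP_n\mid V^{-n}\scrB)=nh .
\end{equation}

{\em Step 2.} Let $\Lambda=(b^{-n}\ZZ/\ZZ)^2$ act on $W$ by translation in the fibres. The atom of $V^{-n}\scrB$ containing $w$ is $w+\Lambda$. Let $\mu_w$ be the conditional measure on this atom, and define a probability vector $\varphi_w$ on $\Lambda$ by
\[
\varphi_w(g)=\mu_w(\{w+g\}).
\]
Let $\scrF$ be generated by $\scrC$ and the functions $w\mapsto\varphi_{V^iw}$, $i\geq0$. Clearly $V^{-1}\scrF\subset\scrF$. We claim that
\begin{equation}\label{claim}
H(\scrP_m\mid\scrC)-H(\scrP_m\mid\scrF)=o(m)\qquad(m\to\infty).
\end{equation}

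The map $U$ preserves $\mu$ and $V^{-n}\scrB$, so $U_*\mu_w=\mu_{Uw}$ almost everywhere. Hence $\varphi_{V^iUw}$ is obtained from $\varphi_{V^iw}$ by a permutation of $\Lambda$ that depends only on $\omega$. Let $\scrQ_j$ be the finite partition that records the integers $\lfloor2^j\varphi_{V^iw}(g)\rfloor$ for $0\leq i\leq j$ and $g\in\Lambda$. Then $U^{-1}(\scrC\vee\scrQ_j)=\scrC\vee\scrQ_j$, and these $\sigma$-algebras increase to $\scrF$.

Let $\scrR$ be induced by the partition of $\TT^2$ into squares of side $1/(M+3)$, and put $\scrR_m=\bigvee_{|i|\leq m}U^{-i}\scrR$. Lemma \ref{lem:rel}, now with $S=U$, yields
\begin{equation}\label{Rsmall}
H(\scrR_m\mid\scrC)-H(\scrR_m\mid\scrF)=o(m).
\end{equation}

Choose an integer $C$ with $2^{C/2}\geq b$. Suppose that $(\omega,\theta)$ and $(\omega,\theta')$ lie in the same atom of $\scrR_{Cm}$. For $|i|\leq Cm$ their images under $U^i$ differ by $(d_i,d_{i-1})$, where the $d_i$ are real numbers of absolute value at most $1/(M+3)$. The integer $d_{i+1}-\omega_{i+1}d_i-d_{i-1}$ has absolute value less than one, so it vanishes. Lemma \ref{lem:hyp} now gives $|d_0|+|d_{-1}|\leq\frac12b^{-m}$. Thus, once $\omega$ is given, an atom of $\scrR_{Cm}$ meets at most nine atoms of $\scrP_m$, and $H(\scrP_m\mid\scrR_{Cm}\vee\scrC)\leq\log9$. By the chain rule and the inclusion $\scrC\subset\scrF$,
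\begin{align*}
0\leq H(\scrP_m\mid\scrC)-H(\scrP_m\mid\scrF)
&\leq H(\scrP_m\vee\scrR_{Cm}\mid\scrC)-H(\scrP_m\vee\scrR_{Cm}\mid\scrF)\\
&\leq H(\scrR_{Cm}\mid\scrC)-H(\scrR_{Cm}\mid\scrF)+\log9 .
\end{align*}
Together with \eqref{Rsmall} this proves \eqref{claim}.

{\em Step 3.} We show that $\varphi_w$ is almost surely the uniform distribution on a subgroup of $\Lambda$. The chain rule, the invariance of $\mu$ and the inclusion $V^{-1}\scrF\subset\scrF$ give
\[
H(\scrP_{nN}\mid\scrF)\leq\sum_{j=0}^{N-1}H(\scrP_n\mid V^{-n}\scrP_{nj}\vee\scrF).
\]
As $j\to\infty$ the summand tends to $H(\scrP_n\mid V^{-n}\scrB\vee\scrF)$. Dividing by $N$ and using \eqref{nh} and \eqref{claim}, we find that
\begin{equation}\label{equality}
nh\leq H(\scrP_n\mid V^{-n}\scrB\vee\scrF)\leq H(\scrP_n\mid V^{-n}\scrB)=nh .
\end{equation}
Since $\scrP_n\vee V^{-n}\scrB=\scrB$, we also have, for every $j$,
\[
nh=H(\scrP_n\vee\scrQ_j\mid V^{-n}\scrB)=H(\scrQ_j\mid V^{-n}\scrB)+H(\scrP_n\mid V^{-n}\scrB\vee\scrQ_j).
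\]
By \eqref{equality} the last term equals $nh$, so $H(\scrQ_j\mid V^{-n}\scrB)=0$. Therefore $w\mapsto\varphi_w$ agrees almost everywhere with a $V^{-n}\scrB$-measurable function.

For almost every $w$ and every $g$ in the support of $\varphi_w$, we thus have $\varphi_{w+g}=\varphi_w$. We also have $\mu_{w+g}=\mu_w$, that is, $\varphi_{w+g}=\varphi_w(\,\cdot+g)$. So $\varphi_w$ is invariant under translation by each element of its support. Since $\varphi_w(0)>0$ almost surely, the support is a subgroup $\Lambda_w$, on which $\varphi_w$ is uniform. Moreover $w+\Lambda_w\subset Y$ almost surely, because $\mu(Y)=1$.

Each atom of $\scrP_n$ contains exactly one point of $w+\Lambda$. So \eqref{nh} says that $\int\log\#\Lambda_w\,d\mu(w)=nh$. We conclude that, for every $n$, some fibre of $Y$ contains a coset of a finite subgroup of $\TT^2$ of order at least $\e^{nh}$.

{\em Step 4.} By the pigeonhole principle these subgroups contain non-zero elements represented by vectors $g_n\in\RR^2$ with $g_n\to0$. Pass to a subsequence along which $g_n/|g_n|$ and a base point of the coset converge. Since $Y$ is closed, it contains $\{\omega\}\times(\theta+\RR v)$ for some $(\omega,\theta)\in W$ and $v\in\RR^2\setminus\{0\}$.

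If the direction of $v$ is irrational, this line is dense in its fibre and we are done. Otherwise take $v$ to be a primitive integer vector. For each $i\in\ZZ$, the image of the line under $U^i$ lies in $Y$ and is a closed geodesic in a fibre, with primitive direction vector $v_i$. By Lemma \ref{lem:hyp} the $v_i$ are unbounded. A closed geodesic of direction $v_i$ is $|v_i|^{-1}$-dense in $\TT^2$. As $\Sigma$ is compact and $Y$ is closed, $Y$ contains a full fibre.
\end{proof}

\section{Density in the space of lattices; proof of Theorem \ref{thm:dense}}\label{sec:lattices}

Theorem \ref{thm:dense} is the case $\scrA=\{\alpha\}$ of the following statement.

\begin{prop}\label{prop:dense}
Suppose that $\scrA\subset B_M$ is not $b$-resonant, $\beta$ is irrational and $R\geq1$. Let $\alpha$ run over $\scrA$ and $n$ over the non-negative integers. Then
\begin{enumerate}
\item[(i)] the numbers $b^nq_k(\alpha)\beta$ with $k\geq R$ are dense in $\TT$;
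\item[(ii)] the points $\Gamma A_T(\alpha,b^n\beta)$ with $T_1,T_2\geq R$ are dense in $X_3$.
\end{enumerate}
\end{prop}

\begin{proof}
By Propositions \ref{prop:entropy} and \ref{prop:rigid}, the set $Y$ defined by \eqref{Ydef} contains a fibre $\{\omega\}\times\TT^2$. Projecting to the coordinate $\theta_1$ gives (i).

For (ii), take $T=\diag(q_k,1)$ and put $\varepsilon=(-1)^k$. The integer vectors $(q_k,0,-p_k)$, $(q_{k-1},0,-p_{k-1})$ and $e_2=(0,1,0)$ form a basis of $\ZZ^3$. By \eqref{cf}, their images under $A_T(\alpha,\xi)$ are
\[
v=\Big(1,0,\frac{\varepsilon x_k}{1+r_kx_k}\Big),\qquad
v'=\Big(r_k,0,\frac{-\varepsilon}{1+r_kx_k}\Big)
\]
and
\[
(0,1,q_k\xi)=e_2+\varepsilon\big(q_{k-1}\xi\,v-q_k\xi\,v'\big).
\]
For $\varepsilon=\pm1$ let $v_\varepsilon,v'_\varepsilon$ be given by the same formulas, with $r(\omega),x(\omega)$ in place of $r_k,x_k$. For $\theta\in\TT^2$ define the unimodular lattice
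\[
\Delta_\varepsilon(\theta)=\ZZ v_\varepsilon+\ZZ v_\varepsilon'+\ZZ\big(e_2+\varepsilon(\theta_2v_\varepsilon-\theta_1v_\varepsilon')\big).
\]
Every $(\omega,\theta)$ lies in $Y$. So for every $\theta$ there is a sign $\varepsilon$ such that $\Delta_\varepsilon(\theta)$ is a limit of lattices $\ZZ^3A_T(\alpha,b^n\beta)$, with $\alpha\in\scrA$, $T=\diag(q_k,1)$ and $k\to\infty$.

We now use a standard consequence of ergodicity, see \cite[Sections 3 and 5]{HM}: for Lebesgue almost every $\gamma\in\RR^2$, the lattices
\[
\big(\ZZ e_1+\ZZ e_2+\ZZ(\gamma,1)\big)\diag(\e^t,\e^t,\e^{-2t}),\qquad t\geq t_0,
\]
are dense in $X_3$ for every $t_0$. The linear map sending $e_1,e_2,e_3$ to $v_\varepsilon,v'_\varepsilon,e_2$ has determinant $\pm1$. It takes the lattice with $\gamma=\varepsilon(\theta_2,-\theta_1)$ to $\Delta_\varepsilon(\theta)$, and it conjugates the above flow to $g_t=\diag(\e^t,\e^{-2t},\e^t)$. Hence we can fix $\theta$ so that, for both signs, the set $\{\Delta_\varepsilon(\theta)g_t\mid\e^{2t}\geq R\}$ is dense in $X_3$.

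Finally,
\[
A_{\diag(q_k,1)}(\alpha,\xi)\,g_t=A_{\diag(q_k\e^{-t},\,\e^{2t})}(\alpha,\xi).
\]
For fixed $t$ and large $k$ we have $q_k\e^{-t}\geq R$. So, for one of the two signs, every point of this dense set lies in the closure of the set in (ii).
\end{proof}

To pass from lattices to gaps we recall the following from \cite[Section 2]{HM}. For $A\in\SL(3,\RR)$ and $t$ in the interior of $\scrD$, let
\[
F(A,t)=\min\{y>0\mid(x,y)\in\ZZ^3A,\ x\in\RR^2,\ x+t\in\scrD\}.
\]
If $k\in\ZZ^2$ lies in the interior of $\scrD_T$, the gap following $k\cdot(\alpha,\beta)$ has length $(T_1T_2)^{-1}F(A_T(\alpha,\beta),kT^{-1})$. By \cite[Prop.~5]{HM}, for every $N$ there are non-empty open sets $\scrU\subset X_3$ and $\scrV_1,\ldots,\scrV_N\subset\scrD$ such that
\begin{equation}\label{opensets}
F(A,t_i)\neq F(A,t_j)\qquad\text{for }\Gamma A\in\scrU,\ t_i\in\scrV_i,\ t_j\in\scrV_j,\ i\neq j .
\end{equation}

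\begin{cor}\label{cor:gaps}
Under the hypotheses of Proposition \ref{prop:dense}, $G((\alpha,b^n\beta),\scrD_T)$ is unbounded as $\alpha\in\scrA$, $n\geq0$ and $T_1,T_2\geq1$ vary.
\end{cor}

\begin{proof}
Given $N$, choose $R$ so that $\ZZ^2T^{-1}$ meets every $\scrV_i$ whenever $T_1,T_2\geq R$. Proposition \ref{prop:dense} provides $\alpha$, $n$ and such a $T$ with $\Gamma A_T(\alpha,b^n\beta)\in\scrU$. By \eqref{opensets} there are then at least $N$ distinct gaps.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slater}]
Put $J=\diag(-1,-1,1)$ and $\tilde A=J\,{}^{\mathrm t}\!A^{-1}J$. By \cite[Section 5]{HM}, the return times to $\scrD_{T^{-1}}$ under translation by $(\alpha,\xi)$ are the numbers $T_1T_2F(\tilde A,t)$, $t\in\scrD$, with $A=A_T(\alpha,\xi)$. The map $\Gamma A\mapsto\Gamma\tilde A$ is a homeomorphism of $X_3$. So Theorem \ref{thm:dense}(ii) allows us to arrange $\Gamma\tilde A\in\scrU$ with $\xi=b^n\beta$, and \eqref{opensets} applies.
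\end{proof}

\section{Proofs of Theorems \ref{thm:gaps}--\ref{thm:two}}\label{sec:proofs}

Large partial quotients make the Littlewood problems trivial, but for the Steinhaus problem they need a separate argument.

\begin{prop}\label{prop:large}
Let $\scrA$ be a set of irrationals that is not contained in any $B_M$. Let $\beta$ be irrational and $b\geq2$, and assume that $\scrD$ has no two parallel edges. Then $G((\alpha,b^n\beta),\scrD_T)$ is unbounded as $\alpha\in\scrA$, $n\geq0$ and $T_1,T_2\geq1$ vary.
\end{prop}

\begin{proof}
{\em Step 1: the rows.} Fix a large $T_2$. Let $I$ be the set of integers $j$ for which the horizontal line at height $j/T_2$ meets $\scrD$ in a segment of positive length, and let $f_j<g_j$ be the abscissae of its endpoints. Then $I$ consists of $N$ consecutive integers, and $N\to\infty$ with $T_2$. At most two points of $\ZZ^2\cap\scrD_T$ lie in other rows. Each of them destroys at most one gap, so we may discard them at the cost of $2$ in our lower bound.

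Let $I^\circ$ be $I$ without its two extreme elements. We claim that, for each fixed integer $d$,
\begin{equation}\label{twice}
\text{$g_j-f_{j+d}$ takes no value more than twice, for $j,j+d\in I^\circ$.}
\end{equation}
Indeed, on the open interval of heights, the right boundary $g(u)$ of $\scrD$ is concave and the left boundary $f(u)$ is convex. So $g(u)-f(u+d/T_2)$ is concave. If it took a value three times, it would be constant on an interval. Both terms would then be affine there with the same slope, and $\scrD$ would have two parallel edges.

Choose $Q\geq1$ so that $Q(g_j-f_j)>2$ for all $j\in I$, and so that any two unequal numbers of the form $g_j-f_{j'}$ differ by more than $4/Q$. Let $C$ be a bound for all $|f_j|$ and $|g_j|$, and put $\eta=(2b\,N!)^{-1}$.

{\em Step 2: the clusters.} By hypothesis there are $\alpha\in\scrA$ and a convergent $p/q$ of $\alpha$ such that $\rho=q\alpha-p$ satisfies
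\[
0<2CQ\,q|\rho|<\eta .
\]
If $\|z\|<1/(2b)$ then $\|bz\|=b\|z\|$. Since $N!\,q\beta$ is irrational, we can therefore choose $n$ such that $\xi=b^n\beta$ satisfies $\|N!\,q\xi\|\geq1/(2b)$. This implies $\|dq\xi\|\geq\eta$ for $0<|d|<N$.

Take $T_1=Qq$. For $(i,j)\in\ZZ^2\cap\scrD_T$ with $j\in I$ we have
\[
i\alpha+j\xi=\Big(\frac{ip}q+j\xi\Big)+\frac{i\rho}q .
\]
The bracket takes $qN$ values mod $1$, which we call centres. They are indexed by $(i\bmod q,\,j)$ and are at least $\eta/q$ apart. The last term has absolute value at most $CQ|\rho|<\eta/(2q)$. The points therefore form disjoint clusters, which are ordered on $\TT$ in the same way as their centres. By the choice of $Q$ no cluster is empty. The two extreme points of a cluster in row $j$ are displaced from its centre by $\rho Qf_j$ and $\rho Qg_j$, each up to an error of at most $|\rho|$.

{\em Step 3: the gaps between clusters.} The centres form the full preimage of $\{jq\xi\mid j\in I\}$ under multiplication by $q$. So the centre following one in row $j$ lies in a row $j+d(j)$ that depends only on $j$, at distance $\{d(j)q\xi\}/q$. The map $j\mapsto j+d(j)$ permutes $I$. Since $q\xi$ is irrational, the three gap theorem shows that $d(j)$ takes at most three values. Hence there is a $d$ such that $d(j)=d$ and $j,j+d\in I^\circ$ for at least $(N-4)/3$ indices $j$.

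For such $j$, the gap between the two clusters equals
\[
\frac{\{dq\xi\}}q-|\rho|\,Q\cdot
\begin{cases}g_j-f_{j+d}&\text{if }\rho>0,\\ g_{j+d}-f_j&\text{if }\rho<0,\end{cases}
\]
up to an error of at most $2|\rho|$. By \eqref{twice}, applied with $d$ or $-d$, the last factor takes at least $(N-4)/6$ values. By the choice of $Q$, different values give different gaps. Thus $G((\alpha,\xi),\scrD_T)\geq(N-4)/6-2$, and $N$ is arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
Take $\scrA=\{\alpha\}$. Apply Corollary \ref{cor:gaps} if $\alpha$ is badly approximable, and Proposition \ref{prop:large} if it is not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\alpha$ is not badly approximable, then $\liminf q\|q\alpha\|=0$ and there is nothing to prove. Otherwise take $q=q_k$. We have $q_k\|q_k\alpha\|<1$, and Theorem \ref{thm:dense}(i) makes $\|b^nq_k\beta-\delta\|$ arbitrarily small with arbitrarily large $k$.
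\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
By \eqref{oneprime} it suffices to treat primes $p\notin E(\alpha)$. If $\alpha$ is not badly approximable, \eqref{dualconcl} holds already with $y=0$. If $\beta$ is rational it holds with $x=0$.

In the remaining case let $\epsilon>0$. Consider the lattices containing a vector whose coordinates have a non-zero product of absolute value less than $\epsilon$. They form a non-empty open subset of $X_3$. By Theorem \ref{thm:dense}(ii) and \eqref{AT}, there are integers $x,y_0,z$ and $n\geq0$ with
\[
0<|x|\,|y_0|\,|x\alpha+y_0p^n\beta+z|<\epsilon .
\]
Put $y=p^ny_0$. Then $xy\neq0$ and $1\leq|y|\,|y|_p\leq|y_0|$, which proves \eqref{dualconcl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $\scrA=\{a^m\alpha\mid m\geq0\}$. If $\scrA$ is not contained in any $B_M$, then $\inf_{q,m}q\|a^mq\alpha\|=0$. This gives the first claim, and Proposition \ref{prop:large} gives the second. If $\scrA\subset B_M$, then $\scrA$ is not $b$-resonant by Proposition \ref{prop:orbit}. The first claim follows from Proposition \ref{prop:dense}(i) with $q=q_k(a^m\alpha)$, and the second from Corollary \ref{cor:gaps}.
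\end{proof}

\end{document}
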